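\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\title{Positivity of the Canonical Bundle of Subvarieties of Arithmetic Ball Quotients}
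\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=\Gamma\backslash\B^n$, where $\Gamma\subset\PU(n,1)$ is any non-cocompact arithmetic lattice. We prove that every subvariety of $X$ of dimension at least $Cn^{2/3}\log n$ is of general type, where $C$ is an absolute constant. There is no assumption on the level, the field of definition or the depth of the cusps, and $\Gamma$ may have torsion. More precisely, if $(Y,D)$ is a smooth model of the subvariety together with its cuspidal and branch divisors, then $K_Y-(r-1)D$ is big once $\dim Y\ge C(rn)^{2/3}\log n$. The proof combines a count of short vectors in indefinite lattices with a Wronskian whose order is controlled by the Ax--Schanuel theorem.
\end{abstract}

\maketitle

\section{Introduction}
\renewcommand*{\thetheorem}{\Alph{theorem}}

Let $X$ be the quotient of a bounded symmetric domain by a lattice $\Gamma$, and let $Y$ be a smooth projective model of a subvariety $V\subset X$. Negative curvature makes $K_Y+D$ big, where $D$ consists of the divisors that run into the cusps or along which the uniformization ramifies. To prove that $V$ is of general type, one has to subtract $D$. This can be done for all $V$ after replacing $X$ by a deep enough cover \cite{Bru}. For torsion-free ball quotients with smooth toroidal compactification, Memariansorkhabi \cite{Mem} showed that it can be done on $X$ itself if the cusps have uniform depth greater than $4\pi$. Cadorel \cite{Cad} showed that for these quotients no depth is needed when $\dim V\ge 6$.

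These hypotheses exclude full unitary groups, and so the coarse moduli spaces that they uniformize. For such groups $D$ has components coming from torsion elements, and the quotient can even be rational. In this paper we treat subvarieties of these quotients. By a Picard modular variety we mean $X=\Gamma\backslash\B^n$, $n\ge2$, where $\Gamma\subset\PU(n,1)$ is an arbitrary non-cocompact arithmetic lattice. Our main result is the following.

\begin{theorem}\label{A}
There is an absolute constant $C$ such that, in every Picard modular variety of dimension $n$, every irreducible subvariety of dimension at least $Cn^{2/3}\log n$ is of general type.
\end{theorem}

The lattice may be maximal, and the subvariety may be singular or lie in the singular locus of $X$. Some lower bound on the dimension is necessary: Memariansorkhabi and Yeung \cite{MY} construct rational curves for every $n$, even with $\Gamma$ neat.

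For lattices with torsion, most earlier work concerns the case $V=X$. Tai \cite{Tai} treated Siegel modular varieties and Ma \cite{Ma} treated orthogonal ones. For the ball, Maeda \cite{Mae} estimated the obstruction coming from reflections. Horinaga, Maeda and Yamauchi \cite{HMY} then proved that $X$ is of general type for even $n>207$, for arithmetic subgroups of unitary groups and under a restriction on the field; see also \cite{HM}. These arguments use cusp forms of low weight, volume formulas and the singularities of $X$. For $V=X$ they give far better numerical bounds than ours. For proper subvarieties there are criteria in terms of the singularities \cite{CRT,CDG}, and Weissauer's theorem on subvarieties of small codimension in Siegel modular varieties \cite{Wei}. Theorem \ref{A} reaches codimension $n-o(n)$.

We prove a more precise statement, which includes cocompact lattices and allows us to subtract a multiple of $D$. Let $\widetilde V\subset\B^n$ be an irreducible component of the preimage of $V$. The map $\widetilde V\to V$ is an unramified covering over a smooth dense Zariski open set. Choose a smooth projective compactification $Y$ of such a set, with simple normal crossing boundary. Let $D$ be the union of the boundary components around which the covering has non-trivial monodromy. We call $(Y,D)$ a \emph{model} of $V$.

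\begin{theorem}\label{B}
There is an absolute constant $C$ with the following property. Let $\Gamma\subset\PU(n,1)$ be an arithmetic lattice defined by a Hermitian form over a CM field $E$, and put $N=[E:\Q](n+1)$. Let $(Y,D)$ be a model of an irreducible subvariety of $\Gamma\backslash\B^n$ of dimension $m$, and let $r\ge1$ be rational. If
$$m\ge C(rN)^{2/3}\log N,$$
then $K_Y-(r-1)D$ is big.
\end{theorem}

In \cite{Mem}, the range of $r$ for which this divisor is positive is governed by the depth of the cusps. In Theorem \ref{B} it depends only on $m$ and $N$. In terms of moduli, we obtain the following.

\begin{Corollary}\label{C}
Consider a family of polarized abelian varieties of dimension $g\ge2$ with maximal variation over a smooth irreducible variety $S$. Suppose that a CM field acts on the family up to isogeny, compatibly with the polarization, with signature $(n,1)$ at one place and definite signature at the others. If $S$ is not of general type, for instance if it is uniruled, then $\dim S\le Cg^{2/3}\log g$ for an absolute constant $C$.
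\end{Corollary}

We do not know whether the bound in Theorem \ref{A} can be made independent of $n$, and our method does not give this. We also make no claim about entire curves or about non-arithmetic lattices.

The difficulty for a proper subvariety is that an element of $\Gamma$ can act on $\widetilde V$ as a reflection while its fixed locus in $\B^n$ has very large codimension. We sort the components of $D$ by the rank of $\gamma-1$, where $\gamma$ is the local monodromy, and use two unrelated sources of positivity.

If the rank is at most about $m/\log N$, then Minkowski's theorem attaches a short lattice vector to the component. We show that the tubes defined by all short vectors have total volume less than that of $V$. A plurisubharmonic envelope turns this inequality into a singular metric on the Hodge line bundle, with poles along all such components at once. If the rank is larger than about $(N/m)^2$, then a Wronskian of the period map vanishes to high order along the component. The Ax--Schanuel theorem shows that only about $n/m$ differentiations are needed to form the Wronskian, and this bounds its degree in terms of $K_Y+D$. Up to logarithms, the two ranges meet when $m=N^{2/3}$.

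Several ingredients are borrowed. Volume growth of subvarieties in tubes and horoballs goes back to Hwang--To \cite{HT} and Bakker--Tsimerman \cite{BT}, and weights supported on horoballs are used in \cite{BT,Mem}. We use Zarhin's trick \cite{Zar} and the polynomial bound for sets with few distances \cite{DGS}. The envelope argument adapts one of Darvas, Di Nezza and Lu \cite{DDL}. Deducing transversality from Ax--Schanuel is familiar from the study of Hodge loci \cite{BKU,KU}.

\numberwithin{theorem}{section}

\section*{Outline of the paper}
In \S\ref{back} we set up the Hodge bundles and attach an age to each boundary divisor. In \S\ref{wr} we prove the positivity of twists of the log-canonical bundle by divisors of large age. In \S\ref{tubes} we estimate the volume of the tubes, and in \S\ref{hodge} we deduce the positivity of twists of the Hodge line bundle. Theorem \ref{B}, Theorem \ref{A} and Corollary \ref{C} are proved in \S\ref{app}.

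\section{Background}\label{back}

\subsection{Arithmetic ball quotients}
Let $E\subset\C$ be a CM field of degree $d$, with maximal totally real subfield $F$. Let $(H,h)$ be a Hermitian space of dimension $n+1$ over $E$. We assume that it has signature $(n,1)$ at the given embedding and is positive definite at the other real places of $F$. Put
$$W=H\otimes_E\C,\qquad N=\dim_\Q H=d(n+1).$$
The ball $\B^n$ is the set of negative lines in $W$. The lattices in Theorem \ref{B} are the subgroups $\Gamma\subset\PU(W)$ commensurable with the image of an arithmetic subgroup of $\SU(H)$. Such a group consists of rational points of the adjoint group \cite{Bor1}, so its elements are represented by $E$-linear similitudes of $H$. For $n\ge2$, the non-cocompact arithmetic lattices are exactly those with $d=2$.

\subsection{The span of a subvariety}

\begin{Lemma}\label{span}
Let $\Gamma_0\subset\SU(H)$ be a neat arithmetic group. Let $Z\to\Gamma_0\backslash\B^n$ be a non-constant morphism from a smooth connected variety, and let $W_Z\subset W$ be spanned by the image of a lift $\widetilde Z\to\B^n$. Then the Zariski closure of the monodromy acting on $W_Z$ contains $\SL(W_Z)$. Moreover, $W_Z$ is an isotypic component of the monodromy representation, and it is defined over $\overline\Q$.
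\end{Lemma}

\begin{proof}
The connected algebraic monodromy group $G$ is semisimple. The lift lies in an orbit of $G(\R)^+$ which is a totally geodesic complex submanifold (\cite{And}, \cite[\S3]{Moo}). Such submanifolds of $\B^n$ are linear sections. Since $G$ preserves $W_Z$, the orbit is the whole ball of $W_Z$. A semisimple group acting transitively on this ball contains $\SU(W_Z)$, which gives the first claim.

We have $W=W_Z\oplus W_Z^\perp$. The second summand is unitary, while the first is irreducible and not unitary. So $W_Z$ is an isotypic component of a semisimple representation defined over $E$, and is therefore defined over $\overline\Q$.
\end{proof}

\begin{Lemma}\label{red}
Let $(Y,D)$ be a model of a subvariety $V$ of dimension $m\ge2$. After replacing $(E,H,\Gamma)$ by data of the same kind, without increasing $N$, there are a homomorphism $\pi_1(Y\setminus D)\to\Gamma$ and an equivariant holomorphic map from the universal cover of $Y\setminus D$ to $\B^n$ such that:
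\begin{enumerate}[label=(\roman*)]
\item the map is generically immersive and its image spans $W$;
\item the monodromy around each component of $D$ is non-trivial.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $W'$ be the span of $\widetilde V$, and let $\Gamma_V$ be the stabilizer of $\widetilde V$. Since $\widetilde V$ is irreducible, an element fixing it pointwise is scalar on $W'$. So the deck group of $\widetilde V\to V$ is the image of $\Gamma_V$ in $\PU(W')$. By Riemann's extension theorem and the maximum principle, the map to the ball extends across the boundary components with trivial monodromy. It remains to find an arithmetic structure on $W'$.

By Lemma \ref{span}, $W'$ is an irreducible isotypic component for a subgroup $\Gamma_1$ of a neat arithmetic group, whose image has finite index in $\Gamma_V$. Let $E'\supset E$ be the field of definition of $W'$. The conjugates of $W'$ over $E$ are distinct isotypic components. Their sum descends to a subspace $H'\subset H$ with $\operatorname{End}_{E[\Gamma_1]}(H')=E'$ and $H'\otimes_{E'}\C=W'$.

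At each archimedean place the irreducible summands of $H'$ are non-degenerate and pairwise orthogonal, because they are pairwise non-isomorphic and those other than $W'$ lie in a definite space. Thus taking adjoints acts on $E'$ as complex conjugation in every embedding. Hence $E'$ is CM, and $h|_{H'}=\tr_{E'/E}h'$ for a Hermitian form $h'$ with the required signatures.

Similitudes representing $\Gamma_V$ preserve $W'$ and its conjugates, so they are $E'$-linear similitudes of $h'$. The image of $\Gamma_V$ preserves a lattice in the Lie algebra of $\PU(H')$, since a subgroup of finite index does. It therefore lies in an arithmetic lattice.
\end{proof}

From now on we assume the conclusions of Lemma \ref{red}. In particular $m\le n$.

\subsection{A unimodular lattice}
Let $\widetilde\Gamma$ be the group of isometries of $H$ whose image lies in $\Gamma$ and whose determinant is a root of unity. It contains an arithmetic subgroup of $\SU(H)$ with finite index, so it preserves a $\Z$-lattice $\Lambda_0\subset H$. Let $b$ be the rational symmetric bilinear form on $H$ with $b(v,v)=\tr_{F/\Q}h(v,v)$. We extend it to $H^8$ as an orthogonal sum, and write $b(v)=b(v,v)$.

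\begin{Lemma}
There is a $\widetilde\Gamma$-stable lattice $\Lambda\subset H^8$ on which $b$ is integral and unimodular.
\end{Lemma}

\begin{proof}
Scale $\Lambda_0$ so that it is integral, and let $k\ge1$ annihilate $\Lambda_0^\vee/\Lambda_0$. By the four squares theorem there is an integer $4\times4$ matrix $J$ with $J^tJ=(k-1)I$. Take
$$\Lambda=\{(x,x')\in(\Lambda_0^\vee)^4\times(\Lambda_0^\vee)^4:\ x'\equiv Jx \bmod \Lambda_0^4\}.$$
This lattice is stable and integral. It contains $\Lambda_0^8$ with index $[\Lambda_0^\vee:\Lambda_0]^4$, so it is unimodular.
\end{proof}

\subsection{Hodge bundles}
Fix a neat subgroup $\Gamma_0\subset\widetilde\Gamma\cap\SU(H)$ of finite index, and put $X_0=\Gamma_0\backslash\B^n$. Take a connected finite \'etale cover of $Y\setminus D$ whose monodromy lies in $\Gamma_0$. Compactify it to $\pi:Y'\to Y$, with $Y'$ smooth projective and $D'=\pi^{-1}(D)$ a simple normal crossing divisor. By \cite{Bor2}, $Y'$ maps to the Baily--Borel compactification of $X_0$. The preimage $Y^\circ$ of $X_0$ is proper over $X_0$.

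Let $(\cW,\nabla)$ be the canonical extension to $Y'$ of the flat bundle with fibre $W$. Its determinant is trivial. The tautological line extends to a subbundle $L\subset\cW$ by Schmid's nilpotent orbit theorem \cite{Sch}. In a local frame $z$, the Hodge metric on $L$ has weight and curvature
$$\phi=-\log|h(z,z)|,\qquad \omega=\ddb\phi .$$
The bundles $L$ and $(\cW/L)^*$ are summands of the Hodge bundle of a variation of weight one with unipotent local monodromy. So they are nef, and
$$\Vol:=\int_{Y^\circ}\omega^m=(2\pi)^mL^m;$$
see \cite[\S5]{Kol}. In particular $L$ is big. Writing $\cT=T_{Y'}(-\log D')$, the connection induces an injection of sheaves
\begin{equation}\label{KS}
\cT\longrightarrow L^{-1}\otimes(\cW/L).
\end{equation}

\subsection{Local monodromy}\label{local}
By a \emph{boundary divisor} we mean a component $B$ of $D'$ which is not contracted by $\pi$. Near a general point of $B$, the map $\pi$ is given by $q=t^{e_B}$ in the normal direction. We suppress the other coordinates. Let $\gamma$ be a similitude of $H$ representing the monodromy around $q=0$. Its Jordan decomposition is $\gamma=\gamma_s\exp M$, where $\gamma_s^{e_B}$ is scalar, $M$ is skew-Hermitian, and $M^2=0$.

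Put $\tau=\log q/2\pi i$, and trivialize $\cW$ by the sections $\exp(\tau M)w$ with $w\in W$. By the nilpotent orbit theorem, $L$ is generated by
$$z=\exp(\tau M)s(t),$$
where $s$ is holomorphic and $\exp(\tau M)s(0)$ is negative for $\operatorname{Im}\tau\gg0$. If $M=0$, then $s(0)$ is negative. Otherwise $Mx=\pm i\,h(x,v_\infty)v_\infty$ for an isotropic vector $v_\infty$. Negativity then forces $h(s(0),v_\infty)\ne0$ and fixes the sign, so that
\begin{equation}\label{norm}
-h(z,z)=-h(s,s)+\frac{|h(s,v_\infty)|^2}{2\pi}\log|q|^{-2}.
\end{equation}
In both cases $\phi$ is bounded above.

By equivariance, $s(\exp(2\pi i/e_B)t)$ is proportional to $\gamma_ss(t)$. Hence $s(0)$ is an eigenvector of $\gamma_s$, say with eigenvalue $\zeta_0$.

\begin{definition}
Write the eigenvalues of $\gamma$ on $W$, with multiplicity, as $\zeta_0\exp(2\pi i\varepsilon_j)$, where $0=\varepsilon_0\le\dots\le\varepsilon_n<1$. We call the $\varepsilon_j=\varepsilon_j(B)$ the \emph{exponents} of $B$, and put $\age(B)=\sum_j\varepsilon_j$.
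\end{definition}

\begin{Lemma}\label{sharp}
Let $w_0,\dots,w_n$ be a corresponding eigenbasis for $\gamma_s$. The subsheaf
$$\cW^\sharp=\bigoplus_j t^{e_B\varepsilon_j}\mathcal O\,w_j\subset\cW$$
contains $L$ and is stable under $\nabla_\xi$ for every $\xi\in\cT$.
\end{Lemma}

\begin{proof}
Choose a linear form $\lambda$ with $\lambda\circ\gamma_s=\zeta_0\lambda$ and $\lambda(s(0))\neq0$, and normalize $s$ by $\lambda(s)=1$. Then $s(\exp(2\pi i/e_B)t)=\zeta_0^{-1}\gamma_ss(t)$. Comparing Taylor coefficients gives $s\in\cW^\sharp$. Stability holds because $M$ commutes with $\gamma_s$ and $\xi(t)$ is divisible by $t$.
\end{proof}

Put $\ell=2+\log_2N$. If an integer $k$ has $j$ distinct prime factors, then $k/\varphi(k)\le j+1$ and $\varphi(k)\ge2^{j-1}$. Thus
\begin{equation}\label{euler}
\varphi(k)\le N\quad\Longrightarrow\quad k\le\ell\,\varphi(k).
\end{equation}

\begin{Lemma}\label{small}
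All but at most $4\ell d\age(B)$ of the eigenvalues of $\gamma$ on $W$ are equal to one and the same element of $E$.
\end{Lemma}

\begin{proof}
Ratios of eigenvalues are roots of unity. Among the eigenvalues lying in $E$, if there are any, set aside the one with the smallest exponent, together with its repetitions. By \eqref{euler}, the others in $E$ have exponent at least $1/\ell d$.

Let $A$ be a Galois orbit of eigenvalues over $E$, of size $a\ge2$. Let $\mu_k$ be the group generated by the ratios of its elements. We claim that $k\le\ell da$. Let $\mu_j$ be the stabilizer of $A$ under multiplication. The set $A'$ of $j$-th powers of elements of $A$ is a Galois orbit of size $a/j$. It has trivial stabilizer, and its ratios generate $\mu_{k/j}$. An automorphism fixing $E(\mu_{k/j})$ multiplies all of $A'$ by a single root of unity, so it fixes $A'$ pointwise. Hence any element of $A'$ generates an abelian extension of $E$, which must contain $A'$ and $\mu_{k/j}$. So $\varphi(k/j)\le da/j\le N$, and the claim follows from \eqref{euler}.

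The exponents in $A$ are distinct and differ by multiples of $1/k$. Their sum is therefore at least $a(a-1)/2k\ge a/4\ell d$. Summing over all the orbits, with multiplicity, proves the lemma.
\end{proof}

\section{Positivity of $K_{Y'}+D'$}\label{wr}

In this section we subtract from $K_{Y'}+D'$ the boundary divisors with large exponents. All sums over $B$ run over the boundary divisors. First derivatives give an inequality of Reid--Tai type.

\begin{Proposition}\label{first}
The class
$$K_{Y'}+D'-mL-\sum_B\big(\varepsilon_0(B)+\dots+\varepsilon_m(B)\big)e_BB$$
is pseudo-effective.
\end{Proposition}

\begin{proof}
The $m$-th exterior power of \eqref{KS} is given by $z\wedge\nabla_{\xi_1}z\wedge\dots\wedge\nabla_{\xi_m}z$. By Lemma \ref{sharp} this lies in $\bigwedge^{m+1}\cW^\sharp$, so it vanishes along $B$ to order at least $e_B(\varepsilon_0+\dots+\varepsilon_m)$. The line bundle in the statement thus receives a non-zero map from the nef bundle $\bigwedge^m(\cW/L)^*$.
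\end{proof}

If $\gamma$ acts on $\widetilde V$ as a reflection, this exponent sum can be zero, even when the age is large. To use all the exponents we differentiate $L$ until it generates $\cW$. The number of steps is controlled by the following form of the Ax--Schanuel theorem, a special case of \cite[Theorem A]{BCFN}.

\begin{theorem}[Bl\'azquez-Sanz, Casale, Freitag, Nagloo]\label{AS}
Let $G$ be a semisimple complex group. Let $P\to U$ be a principal $G$-bundle over an irreducible variety, with an algebraic flat connection whose Galois group is $G$. Let $Z\subset P$ be an irreducible subvariety, and let $S$ be an irreducible analytic subset of the intersection of $Z$ with a horizontal leaf. If $\dim Z<\dim S+\dim G$, then the projection of $S$ lies in an irreducible subvariety of $U$ over which the Galois group is a proper subgroup of $G$.
\end{theorem}

Our connections have regular singularities, so their Galois groups are the Zariski closures of their monodromy groups.

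\begin{Lemma}\label{rank}
Let $0\ne\cF\subset\cW$ be a coherent subsheaf of corank $c>0$. For general $x\in Y'$ and general $u\in\cF_x$, the map
$$\sigma_u:T_xY'\longrightarrow\cW_x/\cF_x,\qquad \xi\longmapsto\nabla_\xi u,$$
has rank $\min(m,c)$.
\end{Lemma}

\begin{proof}
Work over a Zariski open set $U\subset Y'\setminus D'$ on which $\cF$ is a subbundle and the map to $X_0$ is an immersion. Suppose that the general rank is $k<\min(m,c)$.

A local flat trivialization of $\cW$ defines a map from the total space of $\cF$ to $W$. The kernel of its differential at $(x,u)$ is isomorphic to $\ker\sigma_u$. By the constant rank theorem, for general $(x,u)$ there is a submanifold $S\ni x$ of dimension $m-k>0$ along which the flat vector $u\neq0$ stays in $\cF$. Since the image in $\B^n$ spans $W$, we may choose $x$ so that its lifts lie in no hyperplane defined over $\overline\Q$.

Let $P\to U$ be the bundle of frames $g:W\to\cW_{x'}$ of determinant one. Its Galois group is $G=\SL(W)$ by Lemma \ref{span}. The subvariety
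$$Z=\{(x',g):g(u)\in\cF_{x'}\}$$
is irreducible of dimension $m-c+\dim G$, and it contains a horizontal lift of $S$. Since $m-c<m-k$, Theorem \ref{AS} places $S$ in a subvariety whose monodromy is not Zariski dense. By Lemma \ref{span}, each lift of that subvariety spans a proper subspace defined over $\overline\Q$. This contradicts the choice of $x$.
\end{proof}

\begin{Proposition}\label{wronski}
Put $\Theta=8(n/m)^2+4\log_2m$. Then
$$\Theta\,(K_{Y'}+D')-\sum_B\age(B)\,e_BB$$
is pseudo-effective.
\end{Proposition}

\begin{proof}
It suffices to check the degree against a movable curve class $\alpha$, that is, a class which is non-negative on effective divisors. Take degrees and slopes with respect to $\alpha$, and put $\kappa=(K_{Y'}+D')\cdot\alpha$. Harder--Narasimhan filtrations exist for $\alpha$, and $\mu_{\min}$ is additive on tensor products modulo torsion \cite{GKP}.

By \eqref{KS} and nefness, all the Harder--Narasimhan slopes of $\cT$ are non-positive. Counted with multiplicity, they add up to $-\kappa$. For $1\le p\le m$, let $\cT_p\subset\cT$ be the part with slopes at least $-\kappa/p$. Then
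$$\operatorname{corank}\cT_p<p,\qquad \mu_{\min}(\cT_p)\ge-\kappa/p.$$

Given $0\ne\cF\subset\cW$ of corank $c$, call the passage to $\cF'=\cF+\nabla_{\cT_p}\cF$ a \emph{$p$-step}. The sheaf $\cF'/\cF$ is a quotient of $\cT_p\otimes\cF$. Writing $\mu=\mu_{\min}(\cF)-\kappa/p$, we get
\begin{equation}\label{step}
\mu_{\min}(\cF')\ge\mu,\qquad \deg\cF'\ge\deg\cF+\mu\operatorname{rank}(\cF'/\cF).
\end{equation}
By Lemma \ref{rank}, the corank of $\cF'$ is less than $\max(c-m,0)+p$.

Start from $\cF=L$, which has non-negative degree. Let $p_0$ be the power of two with $m/4<p_0\le m/2$. After at most $2n/m$ steps with $p=p_0$, the corank is less than $p_0$. Throughout these steps $\mu\ge-8n\kappa/m^2$.

Next perform one $p$-step for each of $p=p_0/2,p_0/4,\dots,1$. Such a step increases the rank by less than $2p$, and it has $\mu\ge-8n\kappa/m^2-2\kappa/p$. The final sheaf $\cF$ has corank zero. Adding up \eqref{step} gives
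$$\deg\cF\ge-n\cdot\frac{8n\kappa}{m^2}-4\kappa\log_2m=-\Theta\kappa .$$

The Wronskian $\det\cF\to\det\cW=\mathcal O$ therefore vanishes on an effective divisor of degree at most $\Theta\kappa$. Near a general point of $B$ we have $\cF\subset\cW^\sharp$ by Lemma \ref{sharp}. So this divisor contains $B$ with multiplicity at least $e_B\age(B)$.
\end{proof}

\section{Volumes of tubes}\label{tubes}

In this section and the next, we fix an integer $T\ge200$ and assume that
\begin{equation}\label{large}
m\ge500\,T\log N.
\end{equation}
Our goal here is to show that a typical point of $Y^\circ$ sees no vector of $\Lambda$ of size at most $T$.

A point $[z]\in\B^n$ splits $H^8\otimes_\Q\R$ orthogonally into the negative space $(\C z)^8\cong\R^{16}$ and a positive space. For $v=(v_1,\dots,v_8)$, write $v=v^-+v^+$, and put
$$a_v=|v^-|^2=\sum_{j=1}^8\frac{|h(z,v_j)|^2}{|h(z,z)|},\qquad\text{so that}\qquad |v^+|^2=a_v+b(v).$$
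Here $h(z,v_j)$ is computed in $W$. Define
$$\cS=\{v\in\Lambda\setminus0:\ 0\le b(v)\le T\},\qquad \nu_c=\#\{v\in\cS:\ a_v\le c\}.$$
The functions $\nu_c$ are locally bounded and descend to $X_0$. Since the image of $Y^\circ$ spans $W$, no $a_v$ with $v\in\cS$ vanishes identically on its universal cover.

For the local computations, take $z=(\zeta,1)$ and $v_j=(v_j',v_j'')\in\C^n\oplus\C$. Expanding $a_v$ at $\zeta=0$ gives the following relations between Hermitian forms:
\begin{equation}\label{hess}
\ddb a_v=a_v\omega+Q_v,\qquad i\partial a_v\wedge\bar\partial a_v\le a_vQ_v,\qquad 0\le Q_v\le(a_v+b(v))\,\omega,
\end{equation}
where $Q_v(\xi)=\sum_j|\langle\xi,v_j'\rangle|^2$.

For each cusp of $X_0$, choose an isotropic vector $v_\infty\in W$. Scale these vectors so that the horoballs on which
$$y:=|h(z,z)|/|h(z,v_\infty)|^2>1$$
give disjoint embedded cusp neighbourhoods. Put $y=1$ elsewhere. In the cusps, $\ddb\log y=-\omega$ and $|\partial\log y|\le1$. Moreover,
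\begin{equation}\label{growth}
\nu_{4T}=O(y^8).
\end{equation}
Indeed, modulo $\Gamma_0$, a point of a cusp is at bounded distance from a fixed geodesic ray. Along that ray, the ball $\{|v^-|^2+|v^+|^2\le9T\}$ has radius $O(\sqrt y)$ in the $16$ real directions $(\C v_\infty)^8$, and bounded radius in the others. The constant in \eqref{growth} may depend on all the data.

Define $\Delta\Phi\cdot\omega^m=m\,\ddb\Phi\wedge\omega^{m-1}$ on $Y^\circ$. Integrals with no indicated measure are over $Y^\circ$ with respect to $\omega^m$. If $\Phi$ is a $C^2$ function on $X_0$, and both $|\partial\Phi|$ and $\Delta\Phi$ are integrable, then
\begin{equation}\label{stokes}
\int\Delta\Phi=0.
\end{equation}
This follows from Stokes' theorem with cut-off functions of $\log y$. These have uniformly bounded gradient, and they have compact support because $Y^\circ\to X_0$ is proper.

\begin{Lemma}\label{finite}
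We have $\int y^9<\infty$. In particular, $\nu_{4T}$ is integrable.
\end{Lemma}

\begin{proof}
Let $\chi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\delta>0$, put $w(u)=\chi(u)/(\delta+\exp(-9u))$. Then $0\le w'\le9w+c$, with $c$ independent of $\delta$. Apply \eqref{stokes} to $\Phi=\int_0^{\log y}w(u)\,du$. Since $\Delta\Phi\le(w'-mw)(\log y)$, we get $(m-9)\int w(\log y)\le c\Vol$. Now let $\delta\to0$.
\end{proof}

\begin{Lemma}\label{drift}
We have $\int\nu_T\le3\exp(-m/7)\int\nu_{4T}$.
\end{Lemma}

\begin{proof}
Let $f$ be a $C^2$ function which is constant near $0$ and vanishes on $[4T,\infty)$, and suppose that $w(a):=-af'(a)\ge0$. By \eqref{hess}, at $a=a_v$ we have
$$\Delta f(a_v)\le-mw-w'\,\frac{|\partial a_v|^2}{a_v}\le-mw+5T\max(-w',0).$$
By Lemma \ref{finite}, we may apply \eqref{stokes} to $\sum_{v\in\cS}f(a_v)$. Take $k=2m/5$ and $w(a)=\chi(a/\delta)(1-a/4T)_+^k$, with $\chi$ as above, and let $\delta\to0$. Writing $x_v=a_v/4T$, we obtain
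$$0\le\int\sum_{v\in\cS}(1-x_v)_+^{k-1}\big(x_v-\tfrac12\big).$$
A term with $x_v\le\frac14$ is at most $-\frac14(\frac34)^{k-1}$, and every term is at most $\frac12(\frac12)^{k-1}$. Hence $\int\nu_T\le3(2/3)^k\int\nu_{4T}$. Finally, $(2/3)^{2/5}<\exp(-1/7)$.
\end{proof}

In the opposite direction there is a pointwise bound.

\begin{Lemma}\label{count}
At every point of $\B^n$ we have $\nu_{4T}\le N^{61T}(1+\nu_T)$.
\end{Lemma}

\begin{proof}
Sort the vectors counted by $\nu_{4T}$ according to the value of $b(v)$ and the cube of side $1/5$ in $\R^{16}$ that contains $v^-$. There are at most $(T+1)(20\sqrt T+2)^{16}\le N^T$ classes.

For distinct $v,v'$ in one class we have $a_{v-v'}<1$. So the integer $b(v-v')$ lies in $[0,20T]$. If it is zero, then $v-v'$ is counted by $\nu_T$. Hence the class has a subset $A$, of relative size at least $1/(1+\nu_T)$, in which $b(v-v')\neq0$ whenever $v\ne v'$.

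For $v\in A$, consider the polynomial
$$P_v(u)=\prod_{j=1}^{20T}\big(2b(v)-2b(u,v)-j\big).$$
It vanishes on $A\setminus\{v\}$ but not at $v$. So the $P_v$ are linearly independent polynomials of degree at most $20T$ in $8N$ variables. Therefore $|A|\le(8N+1)^{20T}\le N^{60T}$.
\end{proof}

\begin{Proposition}\label{sparse}
We have $\int\nu_T\le\frac13\Vol$.
\end{Proposition}

\begin{proof}
By \eqref{large}, $3\exp(-m/7)N^{61T}\le\frac14$. Lemmas \ref{drift} and \ref{count} give $\int\nu_T\le\frac14\Vol+\frac14\int\nu_T$. The integral is finite by Lemma \ref{finite}, and the claim follows.
\end{proof}

\section{Positivity of $L$}\label{hodge}

We now construct a singular metric on $L$ and subtract from $L$ the boundary divisors whose monodromy has small rank. We begin with a weight function for each tube. For $v\in\cS$, put $\psi_v=G(a_v)$, where
$$G(a)=-\int_a^T\frac{T-u}{u\,(u+b(v))}\,du\quad\text{for }a\le T,\qquad G(a)=0\quad\text{for }a\ge T.$$

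\begin{Lemma}\label{psh}
The weight $\phi+\psi_v$ is plurisubharmonic on $\B^n$.
\end{Lemma}

\begin{proof}
The function $G$ is increasing, concave and locally $C^{1,1}$ on $(0,\infty)$. For $0<a_v<T$, \eqref{hess} gives
$$\omega+\ddb\psi_v\ge(1+aG')\,\omega+(aG')'Q_v=\frac{T+b(v)}{a_v+b(v)}\Big(\omega-\frac{Q_v}{a_v+b(v)}\Big)\ge0.$$
Since $\psi_v\to-\infty$ as $a_v\to0$, the weight is also plurisubharmonic across $\{a_v=0\}$.
\end{proof}

The tubes can overlap many times, so we cannot add these functions. We use their total volume instead.

\begin{Proposition}\label{env}
There is a plurisubharmonic weight $P\not\equiv-\infty$ on $L$ over $Y'$ such that $P\le\phi+\psi_v$ on the universal cover of $Y^\circ$, for every $v\in\cS$.
\end{Proposition}

\begin{proof}
Near the preimage of a cusp, $L$ is generated by the vector $z$ with $h(z,v_\infty)=1$, and $\phi=-\log y$ in this frame. So $\phi+\log y$ extends to a continuous plurisubharmonic weight on $L$ over $Y'$, which is flat where $y>1$. For $c>0$, put
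$$g_0=\phi+\max(0,\log y-c),\qquad g_v=\phi+\max(\psi_v,\log y-c).$$
These weights are continuous and plurisubharmonic by Lemma \ref{psh}. We have $g_v=g_0$ outside the closed set
$$K_v=\{a_v\le T,\ \log y\le c\}.$$
The minimum $g$ of $g_0$ and all the $g_v$ is locally a finite minimum. It is invariant, so it is a continuous weight on $L$ over $Y'$.

Let $P_c$ be the largest plurisubharmonic weight below $g$. It is bounded, since $g\ge\phi+\log y-c$. Write $\MA=(\ddb\,\cdot\,)^m$. We use three standard facts on bounded plurisubharmonic weights \cite{GZ}:
\begin{enumerate}[label=(\roman*)]
\item their Monge--Amp\`ere measures on $Y'$ have total mass $(2\pi)^mL^m=\Vol$;
\item the measure $\MA(P_c)$ is concentrated on $\{P_c=g\}$;
\item locally, if $u\le u'$, then $\MA(u)\le\MA(u')$ on $\{u=u'\}$.
\end{enumerate}
Together they give
\begin{equation}\label{mass}
\Vol\le\int_{\{P_c=g_0\}}\MA(g_0)+\int_{Y^\circ}\sum_v\mathbf 1_{K_v}\MA(g_v).
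\end{equation}

The signed measure $\sum_v(\MA(g_v)-\MA(g_0))$ is $\ddb$ of
$$\sum_v(g_v-g_0)\sum_{j=0}^{m-1}(\ddb g_v)^j\wedge(\ddb g_0)^{m-1-j}.$$
This current descends to $Y^\circ$ and has compact support there, so the signed measure has total mass zero. Its term indexed by $v$ is supported on $K_v$. The last term of \eqref{mass} therefore equals
$$\int_{\{\log y\le c\}}\nu_T\,\MA(g_0).$$
Now $\MA(g_0)$ equals $\omega^m$ on $\{\log y<c\}$ and vanishes on $\{\log y>c\}$. Its mass on $\{\log y=c\}$ is thus the volume of $\{\log y\ge c\}$, which is $O(\exp(-9c))$ by Lemma \ref{finite}. By \eqref{growth} and Proposition \ref{sparse}, the last term of \eqref{mass} is at most $\frac13\Vol+o(1)$ as $c\to\infty$.

Fix a compact set $K\subset Y^\circ$ of volume greater than $\frac12\Vol$. For large $c$, \eqref{mass} shows that $\{P_c=g_0\}$ meets $K$, so $\sup_K(P_c-\phi)=0$. The weights $P_c$ decrease with $c$. Their limit $P$ is therefore not identically $-\infty$, and it satisfies the required inequalities.
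\end{proof}

\begin{definition}
A boundary divisor $B$ is \emph{$R$-small} if its monodromy has a representative $\gamma\in\widetilde\Gamma$ with $\zeta_0=1$, whose generalized $1$-eigenspace has codimension at most $R$ in the $\Q$-vector space $H$.
\end{definition}

\begin{Proposition}\label{low}
Suppose that $1\le R\le T/32$. Then
$$L-\frac1{\ell R}\sum_{B\ R\text{-small}}e_BB$$
is pseudo-effective.
\end{Proposition}

\begin{proof}
We use the notation of \S\ref{local}. For each $R$-small $B$, we find $v\in\cS$ such that
\begin{equation}\label{lelong}
\psi_v\le\frac1{\ell R}\log|q|^2+O(1)
\end{equation}
near a general point of $B$. As $\phi$ is bounded above, the weight $P$ of Proposition \ref{env} then has Lelong number at least $e_B/\ell R$ along $B$. The proposition follows by Siu's decomposition theorem.

\smallskip
\emph{Case 1: $\gamma$ is not unipotent.} Let $\Lambda_\gamma\neq0$ be the sublattice of $\Lambda$ orthogonal to the generalized $1$-eigenspace. Its rank $k$ is at most $8R$. Since $\zeta_0=1$, the generalized $1$-eigenspace in $W$ contains a negative vector. So $\Lambda_\gamma$ is positive definite, and $M$ vanishes on it.

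As $\Lambda$ is unimodular, $\Lambda_\gamma^\vee$ is the orthogonal projection of $\Lambda$. The operator $(\gamma-1)^2$ kills the generalized $1$-eigenspace, so it maps $\Lambda_\gamma^\vee$ into $\Lambda_\gamma$. Its eigenvalues there are non-zero and have modulus at most $4$. Hence $[\Lambda_\gamma^\vee:\Lambda_\gamma]\le4^k$. By Minkowski's theorem there is $v\in\Lambda_\gamma$ with
$$0<b(v)\le4k\le T.$$

By \eqref{euler}, the eigenvalues of $\gamma$ other than $1$ have order at most $\ell R$, so their exponents are at least $1/\ell R$. Lemma \ref{sharp} gives $h(z,v_j)=h(s,v_j)=O(|q|^{1/\ell R})$, and thus $a_v=O(|q|^{2/\ell R})$. Since $G(a)=\frac{T}{b(v)}\log a+O(1)$ as $a\to0$, we obtain \eqref{lelong}.

\smallskip
\emph{Case 2: $\gamma$ is unipotent.} Here $M=\gamma-1\ne0$ preserves $\Lambda$. There can be no definite place, so $d=2$ and $b=\operatorname{Re}h$. With $v_\infty$ normalized as in \S\ref{local}, let
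$$I=\{c\in\C^8:\ (c_1v_\infty,\dots,c_8v_\infty)\in\Lambda\}.$$
This is a full lattice in $\C^8$, because the image of $M$ is rational. By unimodularity, the map $x\mapsto(h(x_j,v_\infty))_j$ sends $\Lambda$ onto the Euclidean dual $I^\vee$. Under this map, the integer-valued form $b(x,Mx')$ becomes the standard symplectic form on $\C^8$, up to sign. So $I^\vee$ has covolume at least $1$, and $I$ has covolume at most $1$.

Minkowski's theorem gives $0\ne c\in I$ with $|c|^2\le16$. The corresponding vector $v$ is isotropic, so it lies in $\cS$. By \eqref{norm},
$$\frac1{a_v}=\frac{\log|q|^{-2}}{2\pi|c|^2}+O(1).$$
In this case $G(a)=1-T/a+\log(T/a)$. Since $T>32\pi$, we get $\psi_v\le\log|q|^2+O(1)$, which implies \eqref{lelong}.
\end{proof}

\section{Application to hyperbolicity of subvarieties}\label{app}

It remains to check that Propositions \ref{first}, \ref{wronski} and \ref{low} together account for every boundary divisor.

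\begin{theorem}[Theorem \ref{B}]
There is an absolute constant $C$ such that $K_Y-(r-1)D$ is big whenever $r\ge1$ and $m\ge C(rN)^{2/3}\log N$.
\end{theorem}

\begin{proof}
The hypothesis survives the reduction of Lemma \ref{red}, since $N$ does not increase. Put
$$R=8r\ell d^2\Theta,\qquad T=\lceil32R\rceil\ge200.$$
We have $\ell=O(\log N)$ and $d^2\Theta=O((N/m)^2\log N)$, so $R=O(r(N/m)^2\log^2N)$, with absolute constants. Since $m^3\ge C^3r^2N^2\log^3N$, for $C$ large enough we have both \eqref{large} and
\begin{equation}\label{last}
m\ge4r\ell R.
\end{equation}

We divide the boundary divisors into three groups. The first consists of those with $\age(B)\ge2r\Theta$.

Let $B$ be any other boundary divisor. By Lemma \ref{small}, all but at most $R/d$ eigenvalues of $\gamma$ equal some $\zeta_1\in E$. This eigenvalue does occur, because $R<n+1$. All the eigenvalues have the same modulus, so the multiplier of $\gamma$ is $\zeta_1\bar\zeta_1$. Replace $\gamma$ by $\gamma/\zeta_1$. It is now an isometry whose eigenvalues are roots of unity, and hence lies in $\widetilde\Gamma$. Its generalized $1$-eigenspace has codimension at most $R$ over $\Q$.

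If $\zeta_0\ne1$, we put $B$ in the second group. By \eqref{euler}, $\zeta_0$ has order at most $\ell R$, so the eigenvalue $1$ has exponent at least $1/\ell R$. At most $R$ of the exponents come from other eigenvalues. By \eqref{last},
$$\varepsilon_0+\dots+\varepsilon_m\ge\frac{m+1-R}{\ell R}\ge2r.$$
If $\zeta_0=1$, then $B$ is $R$-small, and we put it in the third group.

Let $D_j$ be the sum of $e_BB$ over the $j$-th group. By Propositions \ref{wronski}, \ref{first} and \ref{low} respectively, together with \eqref{last}, the classes
$$K_{Y'}+D'-2rD_1,\qquad K_{Y'}+D'-mL-2rD_2,\qquad \tfrac m4L-rD_3$$
are pseudo-effective. Averaging the first two and adding the third shows that
$$K_{Y'}+D'-r(D_1+D_2+D_3)-\tfrac m4L$$
is pseudo-effective. Since $L$ is big, $K_{Y'}+D'-r(D_1+D_2+D_3)$ is big.

Finally, $K_{Y'}+D'$ differs from $\pi^*(K_Y+D)$ by divisors contracted by $\pi$, and so does $D_1+D_2+D_3$ from $\pi^*D$. Pushing forward, we find that $\deg\pi\cdot(K_Y+D-rD)$ is big.
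\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For a Picard modular variety $N=2n+2$. Apply Theorem \ref{B} with $r=1$ and enlarge $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
The first rational homology of a fibre is a Hermitian space as in \S\ref{back}, with $N=2g$, and the monodromy preserves the integral homology. Maximal variation says that the period map from $S$ to the corresponding ball quotient is generically finite onto its image. If $\dim S\ge C(2g)^{2/3}\log(2g)$, then the closure of the image is of general type by Theorem \ref{B}. A variety that is generically finite over a variety of general type is itself of general type. Enlarging $C$ gives the statement.
\end{proof}

\end{document}
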